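\documentclass[reqno]{amsart}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{Introthm}{Theorem}
\renewcommand{\theIntrothm}{\Alph{Introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Fuk}{Fuk}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\stgr}{\underline{\operatorname{mod}}^{\mathbb Z}}

\title[Classification of derived tame algebras]{Classification of derived tame algebras with a full exceptional collection}
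\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to derived equivalence, the derived tame algebras which admit a full exceptional collection. The hypothesis holds for every algebra with an acyclic quiver and for every quasi-hereditary algebra. Apart from the Dynkin and Euclidean quivers of type $E$ and the tubular algebras, only graded skew-gentle algebras occur. Thus tameness alone produces a surface with a line field and orbifold points. The same list describes the graded stable categories of all tame positively graded self-injective algebras. We also show that derived wildness is always witnessed by two or three exceptional objects.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent A finite dimensional algebra is derived tame if its indecomposable complexes of any given size lie in finitely many one-parameter families \cite{GK}. All other algebras are derived wild \cite{BD}. The known derived tame algebras form two groups. The first comes from Dynkin quivers, Euclidean quivers and tubular algebras \cite{Ha,HR}. The second consists of gentle and skew-gentle algebras and their relatives \cite{GP,BMM,BuD}.

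The second group is geometric. Graded gentle algebras describe partially wrapped Fukaya categories of surfaces \cite{HKK,LP,OPS}, and skew-gentle algebras appear when orbifold points of order two are allowed \cite{BSW}. Surfaces also govern many tame self-injective algebras. For example, Opper and Zvonareva \cite{OZ} used trivial extensions of these Fukaya categories to classify Brauer graph algebras up to derived equivalence.

In all of this work the surface is read off from a quiver with relations of a prescribed shape. It leaves open whether a surface is forced by tameness itself. Our main result says that it is, with a short list of exceptions, as soon as there is a full exceptional collection.

\begin{Introthm}[Theorem \ref{ThmMain}]\label{IntroA}
Let $A$ be a connected finite dimensional algebra over an algebraically closed field, and suppose that its category of perfect complexes has a full exceptional collection. Then $A$ is derived tame if and only if it is derived equivalent to one of the following:
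\begin{enumerate}
\item the path algebra of a quiver of type $E_6$, $E_7$, $E_8$, $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$;
\item a canonical algebra of tubular type $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$;
\item a graded skew-gentle algebra.
\end{enumerate}
\end{Introthm}

\noindent The theorem applies to every acyclic quiver with arbitrary relations. More generally it applies to all quasi-hereditary algebras, and hence to all algebras of global dimension at most two \cite{DR}.

The closest earlier result is the classification of derived tame algebras whose quiver is a tree, due to Br\"ustle \cite{Br} and Geiss \cite{Ge}, which followed work of de la Pe\~na \cite{Pe98}. Derived tameness has also been decided for algebras with at most two simple modules \cite{BDF} and for Nakayama algebras \cite{BGV}. The algebras with no families at all were classified by Vossieck \cite{Vo}. To our knowledge, the case of arbitrary acyclic quivers was open.

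The proof uses just two consequences of tameness, and it shows that they are sufficient. Call an exceptional triple a \emph{dual number triple} if its three morphism spaces are two-dimensional and compose like the multiplication of $\Bbbk[x]/(x^2)$, see Definition \ref{DefMild}.

\begin{Introthm}[Theorem \ref{ThmMain}]\label{IntroB}
An algebra as in Theorem \ref{IntroA} is derived wild if and only if its perfect complexes contain a dual number triple or an exceptional pair $(X,Y)$ with $\sum_i\dim\operatorname{Ext}^i(X,Y)\geq 3$.
\end{Introthm}

\noindent The bound $2$ and the shape of the answer recall the classification of mutation-finite quivers \cite{FST}, although we do not use it.

Our strategy is to probe the category with a Kronecker pair, that is, an exceptional pair with a two-dimensional morphism space. Every object in the complement of the pair restricts to a regular Kronecker module. The summands of this restriction functor behave like marked points of a surface. After mutation, all members of the collection look like arcs which start at one marked point, and the surface can be assembled arc by arc. Each step is a one-point extension, a technique whose use for tame algebras goes back to Ringel \cite{Ri}. A step either attaches a handle or creates an orbifold point. The second possibility reflects an idea of Barmeier, Schroll and Wang \cite{BSW}: a boundary component with one marked point can deform into an orbifold point. The exceptional cases arise when there is no Kronecker pair, or when every pair sees at least three points of its projective line.

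Finally, we return to self-injective algebras. We write $\stgr B$ for the stable category of finite dimensional graded $B$-modules.

\begin{Introthm}[Theorem \ref{ThmSelfinjective}]\label{IntroC}
Let $B=\bigoplus_{i\geq0}B_i$ be a tame graded self-injective algebra with $B_0$ semisimple. Then $\stgr B$ is a finite product of perfect derived categories of algebras from the list in Theorem \ref{IntroA}.
\end{Introthm}

\noindent Every Brauer graph algebra has such a grading, and so has every self-injective algebra with homogeneous relations. Within this class, the link to surfaces which underlies \cite{OZ} is therefore the general rule.

\section*{Conventions}

\noindent The ground field $\Bbbk$ is algebraically closed, of any characteristic. Modules are right modules, and representation-finite algebras count as tame. A \emph{category} is the dg category $\per\Lambda$ of perfect modules over a dg algebra $\Lambda$ with finite dimensional cohomology, and equivalences are quasi-equivalences. Graded algebras have zero differential. The symbols $\Hom$ and $\End$ denote the \emph{graded} spaces of morphisms of all degrees in the homotopy category. We omit shifts when they play no role. The notation $\langle\mathcal A,\mathcal B\rangle$ denotes a semiorthogonal decomposition with $\Hom(\mathcal B,\mathcal A)=0$. A category is \emph{connected} if it is not an orthogonal sum of two non-zero subcategories.

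\section{Skew-gentle algebras and their surfaces}

\noindent This section fixes a description of skew-gentle algebras and collects the facts about surfaces which we need.

\subsection{Threads and thread modules}
We use the standard description of skew-gentle algebras by gluing and blowing up, compare \cite{BMM,BuD}.

\begin{definition}
Let $(H_v)_{v\in V}$ be a finite family of finite, possibly empty, totally ordered sets, called \textbf{threads}. Let $\iota$ be an involution of $H=\bigsqcup H_v$ and let $d\colon H\to\mathbb Z$ be a function. Replace each fixed point $h$ of $\iota$ by two incomparable elements $h^\pm$, and let $I_v$ be the incidence algebra of the poset obtained from $H_v$. Its basis element $[h,h']$, for $h\leq h'$, has degree $d(h')-d(h)$. The associated \textbf{graded skew-gentle algebra} $\Lambda\subseteq\prod_vI_v$ consists of the elements in which $[h,h]$ and $[\iota h,\iota h]$ have the same coefficient whenever $h\neq\iota h$. It is \textbf{gentle} if $\iota$ has no fixed points.
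\end{definition}

\noindent There is one indecomposable projective module for each \textbf{edge} $\{h,\iota h\}$ with $h\ne\iota h$, and one for each $h^\pm$. We view $[h,h']$ as a morphism from the projective of $h$ to that of $h'$. The \textbf{thread module} $b_v$ has the poset of $v$ as a basis, and $[h,h']$ sends $h'$ to $h$.

\subsection{Dissections and boundary arcs}
A \textbf{graded marked surface} $\Sigma$ is a compact connected oriented surface with non-empty boundary, a line field, and finitely many marked points on the boundary, at least one on each component. A \textbf{dissection} is a system of graded arcs between marked points which cuts $\Sigma$ into discs, each containing exactly one boundary segment. The ends of arcs at a marked point form a thread. Hence a dissection defines a graded gentle algebra. We write $\beta_v$ for the boundary arc which comes after all other arcs at the marked point $v$.

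\begin{thm}[{\cite[Section 3]{HKK}, \cite{LP}}]\label{ThmHKK}
The Fukaya category $\Fuk(\Sigma)$ is equivalent to $\per\Lambda$ for the algebra $\Lambda$ of any dissection. Every connected, homologically smooth, finite dimensional graded gentle algebra arises in this way. Morphisms between the arcs of an arc system have a basis formed by the identities and the angles at marked points. The degrees of the $n$ angles of a disc bounded by arcs add up to $n-2$.
\end{thm}

\noindent Adding $\beta_v$ to a dissection shows that $\beta_v$ corresponds to $b_v$. So, up to shift, the thread modules do not depend on the dissection.

\begin{lem}\label{LemSurface}
Suppose that $\Fuk(\Sigma)\neq0$ and let $v$ be a marked point.
\begin{enumerate}
\item If $a\neq v$ and $\Hom(b_v,b_a)\neq0$, then some dissection contains $\beta_v$ as the last arc at $v$ and the only arc at $a$.
\item If $v$ is the only marked point on its boundary component, then $\End(b_v)=\Bbbk\oplus\Bbbk\varepsilon_v$. Otherwise $\End(b_v)=\Bbbk$. If every boundary component has exactly one marked point, then $\sum_v|\varepsilon_v|>0$.
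\item Let $\partial$ be a boundary component with $v\notin\partial$. There is a dissection in which the arcs meeting $\partial$ form one thread $C_1<\dots<C_s<Y<Y'$ at a point $z\in\partial$, with $s\geq 0$. The other end of each $C_i$ is alone in its thread, and the other ends of $Y<Y'$ are the first two elements of the thread at $v$.
\item If there are at least two marked points, then $\Fuk(\Sigma)$ has a full exceptional collection.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The arc $\beta_v$ must join $v$ to $a$. Forget the marked point $a$, choose a dissection, and add $\beta_v$.

(2) The arc $\beta_v$ has an angle with itself exactly when it is a loop, and $\varepsilon_v$ is this angle. Suppose that all boundary arcs are loops. Take a dissection with $p$ angles between consecutive arcs and add the boundary arcs. Each disc gains two angles, so the degrees of all angles of all discs add up to $p$. This sum is $\sum_v|\varepsilon_v|$. Finally, $p=0$ would mean that $\Sigma$ is a disc with two marked points.

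(3) Write $\Sigma$ as a boundary connected sum, at $v$, of an annulus containing $\partial$ and a marked surface $\Sigma_1$. Dissect the annulus by two arcs $Y,Y'$ from $v$ to $z$ and by arcs from $z$ to the other marked points of $\partial$. Add a dissection of $\Sigma_1$.

(4) See \cite{CS}. Briefly, the constructions in (1) and (3) split off exceptional sequences and reduce to the case of two marked points. Every such surface has a dissection by arcs which join the two points and are ordered in the same way at both ends.
\end{proof}

\section{Preliminaries on exceptional collections and tameness}

\noindent We introduce the two obstructions to tameness and draw the first consequences from their absence.

\subsection{Mutations and one-point extensions}
A sequence $(E_1,\dots,E_n)$ is \textbf{exceptional} if $\End(E_i)=\Bbbk$ and $\Hom(E_j,E_i)=0$ for $i<j$. It is a \textbf{full exceptional collection} if it also generates the category. For $i<j$ put
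\[h(E_i,E_j)=h(E_j,E_i)=\dim\Hom(E_i,E_j).\]
Two members are \textbf{orthogonal} if $h=0$ and \textbf{parallel} if $h=2$. An exceptional pair $(X,Y)$ has the mutations $(L_XY,X)$ and $(Y,R_YX)$, defined by the triangles
\[\Hom(X,Y)\otimes X\to Y\to L_XY,\qquad R_YX\to X\to\Hom(X,Y)^*\otimes Y.\]
They have the same value of $h$ as $(X,Y)$. Mutation through an exceptional sequence is an equivalence between its two orthogonal complements. A subsequence of a full exceptional collection is called \textbf{extendable}. It can be moved to the end of the collection by mutating the other members. In particular, its mutations are extendable.

A category with a full exceptional collection is smooth and proper, and so are its admissible subcategories. We identify an object $N$ of such a category with the module $N(-)=\Hom(-,N)$, so that objects can be restricted to admissible subcategories. If $\cT=\langle\cS,E\rangle$ with $E$ exceptional, then $\cT$ is determined by $\cS$ and the restriction $M\in\cS$ of $E$, see \cite[Section 4]{KL}. An object of $\cS$, viewed in $\cT$, is the corresponding module extended by zero. A module $b$ on $\cT$ with $\dim b(E)=1$ is the cone of $M\to E\oplus b|_{\cS}$. It is therefore determined by the morphism $M\to b|_{\cS}$ which a generator of $b(E)$ induces.

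\begin{lem}\label{LemStar}
Let $\cS$ have a full exceptional collection and let $N\in\cS$. Then $\cS$ is an orthogonal sum $\cS_1\oplus\cS_0$ of categories with full exceptional collections, such that $N$ vanishes on $\cS_0$ and on no member of the collection of $\cS_1$.
\end{lem}

\begin{proof}
Call a member $E$ attached if $N(E)\neq0$, and choose a collection with as many attached members as possible. Suppose that an attached member $Y$ and an unattached member $Z$ are not orthogonal, and take such a pair at minimal distance. By minimality, the members between them can be moved out of the way by transposing orthogonal neighbours. Now mutate $Z$ through $Y$. The result is attached, a contradiction.
\end{proof}

\subsection{Tame and wild categories}

\begin{definition}
The category $\per\Lambda$ is \textbf{wild} if there are an irreducible affine surface $\operatorname{Spec}R$ and a perfect $\Lambda\otimes R$-module whose fibres at closed points are indecomposable, with each isomorphism class occurring finitely often. Otherwise it is \textbf{tame}.
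\end{definition}

\noindent Full subcategories of tame categories are tame. For a finite dimensional algebra $A$, the category $\per A$ is tame exactly when $A$ is derived tame. Indeed, if $A$ is not derived tame, it is derived wild \cite{BD}, and the one-dimensional $\Bbbk\langle x,y\rangle$-modules give a family as above. Conversely, isomorphism of fibres is a constructible relation between the bases of two families. So finitely many one-parameter families cannot exhaust a family as above.

\begin{prp}\label{PrpListTame}
The algebras listed in Theorem \ref{IntroA} have tame perfect derived categories.
\end{prp}

\begin{proof}
This is known for the first two types \cite{Ha,HR,GK} and for ungraded skew-gentle algebras \cite{GP,BMM}. Let $\Lambda$ be graded skew-gentle. For an edge $E=\{h,h'\}$ with $s=d(h')-d(h)\geq0$, replace $E$ by edges $E_0,\dots,E_s$, where $h\in E_0$ and $h'\in E_s$, and add $s$ new threads $E_{i-1}<E_i$. This defines an ungraded skew-gentle algebra $\Lambda'$. Let $T$ be the sum of the complexes $E_0\to\dots\to E_s$, placed in degrees $d(h),\dots,d(h')$, and of the projectives $h^\pm$, placed in degree $d(h)$.

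There is an evident dg algebra map from $\Lambda$ to the endomorphism complex of $T$. That complex is the sum of the span of the elements $[h,h']$ with $h<h'$ in the old threads, which has zero differential, and of one complex $\Bbbk^{s+1}\twoheadrightarrow\Bbbk^s$ for each edge. Hence the map is a quasi-isomorphism, and $\per\Lambda$ embeds into $\per\Lambda'$.
\end{proof}

\begin{definition}\label{DefMild}
An exceptional sequence $(X,Y,Z)$ is a \textbf{dual number triple} if there are homogeneous bases $f_0,f_1$ of $\Hom(X,Y)$ and $g_0,g_1$ of $\Hom(Y,Z)$ such that
\[g_1f_1=0,\qquad g_0f_1=g_1f_0,\]
and $g_0f_0,\,g_0f_1$ is a basis of $\Hom(X,Z)$. A category is \textbf{mild} if it has no dual number triple and all its exceptional pairs satisfy $h\leq2$.
\end{definition}

\begin{prp}\label{PrpTameMild}
Every tame category is mild.
\end{prp}

\begin{proof}
An exceptional sequence of length at most three leaves no room for higher products. So it generates $\per\Lambda$, where $\Lambda$ is its graded endomorphism algebra. Graded $\Lambda$-modules are dg modules with zero differential, and cohomology detects their decompositions and isomorphisms. It suffices to find a two-parameter family of pairwise non-isomorphic indecomposable graded modules.

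For a pair with $h\geq3$, the graded modules are the representations of a quiver without relations in which every vertex has valency $h$. This quiver has a finite wild subquiver.

For a dual number triple, give $f_i$ and $g_i$ the weight $i$. A module graded by weight is also graded cohomologically, because $|f_1|-|f_0|=|g_1|-|g_0|$. The weight-graded modules are the representations of a covering of $\Lambda$ whose Tits form is
\[\sum_{i\in\mathbb Z}\Big(x_i^2+y_i^2+z_i^2-(x_i+x_{i-1})y_i-(y_i+y_{i-1})z_i+(x_{i-1}+x_{i-2})z_i\Big).\]
Take $z_1=z_2=3$ and $(y_0,x_0,y_1,x_1,y_2,x_2,\dots)=(3,3,9,9,12,11,10,\dots,1)$, with all other entries zero. The value of the form is $33+18-54=-3$. Tame algebras have weakly non-negative Tits forms \cite{Pe91}, so a finite part of the covering is wild. Forgetting the weights preserves indecomposability and identifies only weight shifts of an indecomposable module \cite{GG}. This gives the family.
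\end{proof}

\subsection{Parallel objects}

\begin{lem}\label{LemParallel}
In a mild category, let $X<X'$ be parallel members of an exceptional sequence and let $Z$ be a third member.
\begin{enumerate}
\item We have $h(X,Z)=h(X',Z)$. In particular, being parallel is transitive.
\item If $Z$ is not between $X$ and $X'$, then a general, not necessarily homogeneous, element of $\Hom(X,X')$ acts bijectively on the morphisms to or from $Z$.
\item If $Z$ comes after $X'$ and is parallel to it, there are homogeneous bases $f_1,f_2$ of $\Hom(X,X')$ and $g_1,g_2$ of $\Hom(X',Z)$ such that $g_1f_2=0=g_2f_1$ and $g_1f_1,\,g_2f_2$ is a basis of $\Hom(X,Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $Z$ comes last. Iterated mutation of $(X_0,X_1)=(X,X')$ gives parallel pairs $(X_n,X_{n+1})$ for $n\in\mathbb Z$, and triangles $X_{n-1}\to V_n\otimes X_n\to X_{n+1}$ with $\dim V_n=2$. The numbers $c_n=h(X_n,Z)\leq2$ satisfy $2c_n\leq c_{n-1}+c_{n+1}$. A bounded convex function on $\mathbb Z$ is constant. This proves (1) in this case. It also shows that $\Hom(-,Z)$ turns the triangles into short exact sequences. For $n=0,1$ this says that the Kronecker module $\Hom(X\oplus X',Z)$ has no simple summand. Its dimension vector is $(c,c)$ with $c\leq2$, so it is regular. This proves (2). The case where $Z$ comes first is dual.

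If $Z$ lies between $X$ and $X'$, put $c=h(X,Z)$. The sequence $(L_XZ,X,X')$ gives $h(L_XZ,X')=c$. The triangle defining $L_XZ$ then gives $2c\leq c+h(Z,X')$. The opposite inequality is dual.

For (3), choose elements $f\in\Hom(X,X')$ and $g\in\Hom(X',Z)$ as in (2) and use them to identify the three morphism spaces. Composition becomes a unital product on a two-dimensional space. This algebra is $\Bbbk\times\Bbbk$ or $\Bbbk[x]/(x^2)$. In $\Hom(X,X')$, and likewise in $\Hom(X',Z)$, the elements which do not act bijectively form two lines or one line, respectively. The connected group $\Bbbk^\times$ acts through the grading and permutes these lines, so they are homogeneous. The first case yields the required bases. The second yields a dual number triple.
\end{proof}

\section{Orbifold points and fans}

\noindent In this section we prove a criterion for recognising the perfect derived category of a graded skew-gentle algebra.

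\subsection{Adding an orbifold point}
A \textbf{marked category} is a smooth and proper category $\cS$ with a distinguished module $b$ and a finite family of further modules $b_a$. All of these are considered up to shift, and admissible subcategories are marked by restriction. We write
\[\gamma_{Y,Z}\colon\Hom(Y,Z)\to\Hom_\Bbbk(b(Z),b(Y))\]
for the action on $b$.

Define $\cS\star P=\langle\cS,Y^+,Y^-\rangle$ by adjoining two orthogonal exceptional objects which both restrict to $b$. Its distinguished module $b^+$ is given by the triangle
\begin{equation}\label{EqPetal}
b\to Y^+\oplus Y^-\to b^+,
\end{equation}
and the $b_a$ are extended by zero. The module $b^+$ restricts to $b$ and is one-dimensional on $Y^\pm$. If $\cS=\per\Lambda$ for a skew-gentle algebra $\Lambda$ and $b=b_v$, then this construction appends a fixed point of $\iota$ to the thread $v$. Hence the $o$-fold iterate $\Fuk(\Sigma)\star P^o$ is the perfect derived category of a graded skew-gentle algebra. It corresponds to $\Sigma$ with $o$ orbifold points.

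If $b\neq0$, then $\Hom(-,b^+)$ turns the first map of \eqref{EqPetal} into a map $\Bbbk^2\to\End(b)$ whose image consists of the scalars. Therefore
\begin{equation}\label{EqEnd}
\End(b^+)/\Bbbk\cong\big(\End(b)/\Bbbk\big)[-1].
\end{equation}

\begin{lem}\label{LemPetal}
Let $P=(Y^+,Y^-)$ be a pair of orthogonal exceptional objects in a marked category $\cT=\langle P^\perp,P\rangle=\langle P,{}^\perp P\rangle$. Suppose that $\dim b(Y^\pm)=1$ and $b_a(Y^\pm)=0$ for all $a$. The following are equivalent:
\begin{enumerate}
\item both maps $\gamma_{Z,Y^\pm}$ are bijective for all $Z\in P^\perp$;
\item both maps $\gamma_{Y^\pm,Z}$ are bijective for all $Z\in{}^\perp P$.
\end{enumerate}
If they hold, then $\cT\simeq P^\perp\star P$ and $P^\perp\simeq{}^\perp P$ as marked categories.
\end{lem}

\noindent In this case we call $P$ a \textbf{petal} of $\cT$.

\begin{proof}
Let $F=b(-)^*$, let $R\colon P^\perp\to{}^\perp P$ be the mutation, and put $W^\pm(Z)=\Hom(Z,Y^\pm)^*\otimes FY^\pm$. There is a triangle of dg functors
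\[FR\to F\to W^+\oplus W^-\to FR[1]\]
on $P^\perp$. Condition (1) says that both maps $F\to W^\pm$ are isomorphisms. Since $\Hom(Y^\pm,RZ)=\Hom(Z,Y^\pm)^*[-1]$, condition (2) says that both maps $W^\pm\to FR[1]$ are isomorphisms. But $F\to W^\pm$ is an isomorphism exactly when $W^\mp\to FR[1]$ is. If this holds, then $FR[1]\cong F$, and $b_aR\cong b_a$ is clear. Finally, (1) means that $Y^\pm\to b$ restricts to an isomorphism on $P^\perp$.
\end{proof}

\subsection{Building a surface from a fan}

\begin{definition}
A \textbf{fan} is a full exceptional collection $(E_1,\dots,E_n)$ together with a module $b$ such that:
\begin{enumerate}
\item[(F1)] $\dim b(E_i)=1$ for all $i$;
\item[(F2)] $\gamma_{E_i,E_j}\neq0$ whenever $\Hom(E_i,E_j)\neq0$;
\item[(F3)] if two members are orthogonal, then they are consecutive and each of them has $h=1$ with every other member.
\end{enumerate}
In a mild category, the members which belong to no orthogonal pair split into \textbf{classes} of pairwise parallel objects, by Lemma \ref{LemParallel}.
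\end{definition}

\begin{prp}\label{PrpFan}
A mild category with a fan is equivalent to $\Fuk(\Sigma)\star P^o$ for some $\Sigma$ and $o\geq0$, with $b$ corresponding to the distinguished thread module $b_v$. Here $\Fuk(\Sigma)$ may be zero.

Moreover, let $b'$ be a module which is one-dimensional on the members of one class and zero on all other members. Suppose that $\Hom(Y,Z)$ acts faithfully on $b\oplus b'$ for all $Y<Z$ in this class. Then we can arrange that $b'$ corresponds to $b_u$ for a marked point $u\neq v$.
\end{prp}

\begin{proof}
\textbf{A module for each class.} Let $a$ be a class with last member $Z$. On the subcategory generated by the members before $Z$, define $b_a$ as the fibre of the map $Z\to b$ given by a generator of $b(Z)$. It is one-dimensional on the members of $a$ and zero on the other members. For the class in the second assertion we put $b_a=b'$ instead.

Let $E\in a$, and let $M$ be the restriction of $E$ to the subcategory generated by the earlier members. If $b_a$ is not defined at $E$, then $E=Z$ and there is a triangle
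\begin{equation}\label{EqClosing}
b_a\to M\to b\to b_a[1].
\end{equation}
Otherwise, generators of $b(E)$ and $b_a(E)$ define a map
\begin{equation}\label{EqEdge}
M\to b\oplus b_a,
\end{equation}
and we claim that it is an isomorphism. We test this on an earlier member $X$. It follows from (F2) and (F3) if $X\notin a$, and from the hypothesis if $X\in a$ and $b_a=b'$. In the remaining case apply Lemma \ref{LemParallel}(3) to $(X,E,Z)$. Since $\gamma$ is multiplicative and non-zero, we can number the bases so that $\gamma$ kills $f_2,g_2$ but not $f_1,g_1$. Then $b_a(E)=\Bbbk g_2$, and \eqref{EqEdge} sends $f_1$ and $f_2$ to generators of $b(X)$ and $b_a(X)$.

\smallskip\noindent\textbf{The induction.} Let $\cT_j$ be generated by $E_1,\dots,E_j$, where $j$ does not separate an orthogonal pair. Mark it by $b$ and by those $b_a$ which are defined on it. We prove by induction that
\[\cT_j=\langle P_1,\dots,P_o,\cG\rangle,\]
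where each $P_i$ is a petal of $\langle P_i,\dots,P_o,\cG\rangle$ and $\cG\simeq\per\Lambda$. Here $\Lambda$ is zero or a connected smooth graded gentle algebra, and $b$ and the $b_a$ restrict to the modules of distinct, possibly empty, threads $v$ and $a$.

Let $E=E_{j+1}$. The fibre of $M\to b$ is $0$ or some $b_a$, so it vanishes on the objects of all $P_i$. Thus condition (2) of Lemma \ref{LemPetal} persists for the $P_i$. It remains to treat the extension of $\cG$. There are three cases.

If $(E_{j+1},E_{j+2})$ is an orthogonal pair, the last remark applies to both objects. The pair satisfies condition (1) of Lemma \ref{LemPetal} in $\langle\cG,E_{j+1},E_{j+2}\rangle$. It is therefore a new petal, and the lemma moves it in front of $\cG$.

If \eqref{EqEdge} applies, then $\langle\cG,E\rangle$ belongs to the gentle algebra obtained by appending a new edge to the threads $v$ and $a$. The modules $b$ and $b_a$ extend to its thread modules. The same works if \eqref{EqClosing} applies and splits on $\cG$, after which we forget $b_a$.

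Finally, suppose that \eqref{EqClosing} applies and $b_v\to b_a[1]$ is non-zero on $\cG$. Choose a dissection as in Lemma \ref{LemSurface}(1), and write $Y=\beta_v$. Then $\cG=\langle\cG^\circ,Y\rangle$, where $\cG^\circ$ belongs to the surface without the marked point $a$. The module $b_v$ is the projective at $Y$, and $b_a$ is the simple at $Y$. So $M\to b_v$ is the inclusion of the radical, which is the thread module of $\cG^\circ$ at $v$. Hence $Y$ and $E$ are orthogonal, and $\langle\cG,E\rangle\simeq\cG^\circ\star P$. The remaining marked modules vanish on $Y$ and $E$. Again we have a new petal, which we move to the front.

At $j=n$, repeated use of Lemma \ref{LemPetal} gives $\cT_n\simeq\cG\star P^o$.
\end{proof}

\section{Kronecker pairs and their points}\label{SecKronecker}

\noindent From now on $\cT$ is a connected mild category with a full exceptional collection. We show how Kronecker pairs produce fans, and we locate the exceptional cases.

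\subsection{Points and branches}
A \textbf{Kronecker pair} is an extendable exceptional pair $K=(X,X')$ with $h=2$. Then $\cT=\langle K^\perp,K\rangle$, and $K^\perp$ has a full exceptional collection. A \textbf{point} of $K$ is a homogeneous line $\ell\subseteq\Hom(X,X')$. We call $K$ \textbf{pure} if $\Hom(X,X')$ lies in a single degree. A pair which is not pure has exactly two points.

Let $O_\ell$ be the cone of $\ell\otimes X\to X'$. The Kronecker modules $\Hom(O_\ell,X\oplus X')$ and $\Hom(X\oplus X',O_\ell)$ have dimension vector $(1,1)$ and annihilator $\ell$. It follows that $\Hom(O_\ell,O_{\ell'})=0$ for $\ell\neq\ell'$, and that $\End(O_\ell)$ is a two-dimensional local algebra. For a pure pair it lies in degrees $0$ and $1$.

Let $\pi\colon K^\perp\to\langle K\rangle$ be the projection with $\Hom(\pi Z,W)=\Hom(Z,W)$ for $W\in\langle K\rangle$. Objects of $\langle K\rangle$ are determined by their graded Kronecker modules. So Lemma \ref{LemParallel} shows:
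\begin{equation}\label{EqProjection}
\begin{gathered}
\text{for exceptional $Z\in K^\perp$, the object $\pi Z$ is a sum of $h(Z,X)\leq2$ objects $O_\ell$}\\
\text{at pairwise distinct points $\ell$.}
\end{gathered}
\end{equation}
Hence $\pi$ takes values in the orthogonal sum of the subcategories generated by the $O_\ell$, and it splits as $\pi=\bigoplus_\ell\pi_\ell$. Call $\ell$ \textbf{active} if $\pi_\ell\neq0$. The restrictions of $X$ and $X'$ to $K^\perp$ are the sums of the modules
\[N_\ell=\Hom(\pi_\ell(-),X),\qquad N'_\ell=\Hom(\pi_\ell(-),X').\]
The \textbf{branch} at $\ell$ is the orthogonal summand $\cS_1$ of $K^\perp$ which Lemma \ref{LemStar} provides for $N=N_\ell$, together with its collection.

\begin{lem}\label{LemOrthogonal}
Let $Y,Z\in K^\perp$ be orthogonal exceptional objects with $\pi Y\cong\pi Z\cong O_\ell$ up to shift. Let $Z^\sharp$ be the right mutation of $Z$ through $K$. Then $\Hom(Y,Z^\sharp)\cong\Hom(\pi Y,\pi Z)[-1]$, naturally in $Y$. In particular, $Y$ and $Z^\sharp$ are parallel.
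\end{lem}

\begin{proof}
Apply $\Hom(Y,-)$ to the triangle $Z^\sharp\to Z\to\pi Z$.
\end{proof}

\begin{lem}\label{LemBranch}
The branch at $\ell$ is a fan with respect to $N_\ell$.
\end{lem}

\begin{proof}
Condition (F1) follows from \eqref{EqProjection}. If $\Hom(Y,Z)\neq0$ acted as zero on $N_\ell$, then $\dim N_\ell(L_YZ)=h(Y,Z)+1\geq2$. This contradicts \eqref{EqProjection}, so (F2) holds.

Let $Y$ and $Z$ be orthogonal members. By Lemma \ref{LemParallel}(1), neither is parallel to $X$, so both project to $O_\ell$. Suppose that a third member $W$ has $h\neq1$ with one of them. If $W$ is parallel to one of them, then it is orthogonal to the other. So, after renaming, $Y$ and $W$ are both orthogonal to $Z$, and $Y<W$. By Lemma \ref{LemOrthogonal}, both are parallel to $Z^\sharp$, and hence to each other. The action of $\Hom(Y,W)$ on $\Hom(W,Z^\sharp)$ factors through the local algebra $\End(O_\ell)$. Thus the elements which do not act bijectively form a linear subspace. This contradicts Lemma \ref{LemParallel}(3).

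Finally, if a member lay between $Y$ and $Z$, then (F2) would give a non-zero composition through it. This proves (F3).
\end{proof}

\subsection{Dynkin quivers and weighted projective lines}

\begin{prp}\label{PrpDynkin}
If $\cT$ has no Kronecker pair, it is the derived category of a Dynkin quiver.
\end{prp}

\begin{proof}
Write $\cT=\langle\cS,E\rangle$. By induction, $\cS$ is an orthogonal sum of derived categories $\cS_i$ of Dynkin quivers. Let $M_i\neq0$ be the restriction of $E$ to $\cS_i$. Every indecomposable $Z\in\cS_i$ is projective for a suitable choice of hereditary heart \cite{Ha}. So $(Z,E)$ is extendable, and $\dim M_i(Z)\leq1$.

For a non-zero linear form $\varphi$ on an irreducible root system, every root lies in the span of the roots with $\varphi\neq0$ or is orthogonal to that span. So these roots span the whole space. Hence two non-zero linear forms are both non-zero on some root. Applied to the Euler forms with two summands of $M_i$, this shows that $M_i$ is indecomposable.

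Choose hearts in which the $M_i$ are projective. Then $\cT$ is the derived category of a tree quiver. If the tree is not Dynkin, it has a Euclidean subquiver. This subquiver is derived equivalent to a weighted projective line \cite{GL}, where $(\mathcal O,\mathcal O(\vec c\,))$ is a Kronecker pair.
\end{proof}

\noindent A \textbf{squid algebra} consists of the Kronecker quiver $X\rightrightarrows X'$ and, for finitely many distinct points $\ell$, a linearly oriented arm ending at $X$. The relations say that $\ell$ kills the last arrow of its arm. If the arms have $p_\ell-1$ vertices besides $X$, then the squid is derived equivalent to the weighted projective line, and to the canonical algebra, with weights $(p_\ell)$, see \cite{BB,GL}.

\begin{prp}\label{PrpSquid}
Suppose that $\cT$ has a Kronecker pair and that every Kronecker pair has at least three active points. Then $\cT$ is the derived category of a squid algebra.
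\end{prp}

\begin{proof}
All Kronecker pairs are pure. Fix one, $K=(X,X')$, and any full exceptional collection of $K^\perp$. Suppose that a member $Z$ projects to $O_\lambda\oplus O_\mu$. Some member $Y$ involves a third point $\nu$, and we may assume that it does not involve $\lambda$. Put $c=h(Y,Z)=h(Y,X)\geq1$. Then $\pi Y$ contains at most $c-1$ copies of $O_\mu$. So the mutation of $Y$ through $Z$ involves $\lambda$, $\mu$ and $\nu$, contrary to \eqref{EqProjection}. Thus no member of any collection involves two points. Members at different points are then orthogonal, since otherwise their mutation would involve both. By Lemma \ref{LemStar} and connectedness, $K^\perp$ is the orthogonal sum of its branches.

No branch has two orthogonal members, because Lemma \ref{LemOrthogonal} would give a Kronecker pair which is not pure. Suppose that a branch contains a parallel pair $K'$. Choose members $Y_1,Y_2$ of two other branches. Then $(K',X,R_XY_1,R_XY_2)$ is extendable, its last two members are orthogonal, and both have the same restriction to $K'$ as $X$. Mutate them to the left through $K'$ and apply Lemma \ref{LemOrthogonal} to $K'$. Again we find a Kronecker pair which is not pure.

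So $h=1$ within each branch, and all compositions there are non-zero by (F2). Shift the objects so that $\Hom(X,X')$ and all $\Hom(Y,X)$ lie in degree $0$. Then all morphisms lie in degree $0$, and the endomorphism algebra of the collection is a squid.
\end{proof}

\section{Kronecker pairs with at most two active points}

\noindent This section treats the remaining case, in which a surface appears.

\begin{prp}\label{PrpTwoPoints}
If $\cT$ has a Kronecker pair with at most two active points, then $\cT\simeq\Fuk(\Sigma)\star P^o$ for some $\Sigma$ and $o$.
\end{prp}

\subsection{The obstruction to a global fan}
Let $K=(X,X')$ be such a pair. Choose a homogeneous basis $\alpha,\beta$ of $\Hom(X,X')$ such that the active points are among $u=\Bbbk\beta$ and $v=\Bbbk\alpha$. Then $\alpha\colon N_u\to N'_u$ and $\beta\colon N_v\to N'_v$ are isomorphisms. Put
\[t_u=\alpha^{-1}\beta\in\End(N_u),\qquad t_v=\beta^{-1}\alpha\in\End(N_v).\]
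These endomorphisms vanish on the values at all exceptional objects of $K^\perp$, and their degrees satisfy
\begin{equation}\label{EqDegrees}
|t_u|+|t_v|=0.
\end{equation}

Write $K^\perp=\cV\oplus\cU$, where $\cV$ is the branch at $v$. Since $\cT$ is connected, Lemma \ref{LemStar} gives a collection of $\cU$ whose members all project to $O_u$. A member of $\cV$ on which $N_u$ is non-zero is parallel to $X$. By Lemma \ref{LemParallel}(1), it cannot be orthogonal to a member of $\cU$. So one of the following holds:
\begin{enumerate}
\item[(a)] $N_u$ vanishes on $\cV$, and $\cU$ is the branch at $u$;
\item[(b)] $\cU=0$, and the members of $\cV$ on which $N_u$ is non-zero form a class of the fan $\cV$.
\end{enumerate}

\begin{lem}\label{LemUnobstructed}
If $t_u=0$ or $t_v=0$, then $\cT$ has a fan.
\end{lem}

\begin{proof}
By symmetry we may assume that $t_v=0$. Then the composite $N_v\to X\xrightarrow{\alpha}X'$ vanishes, so $\alpha$ factors through the cone $C$ of $N_v\to X$. Let $b$ be the cone of $C\to X'$. Then $b(X')=\Bbbk$ and $b(X)=\Hom(X,X')/\Bbbk\alpha$, and $b$ restricts to $N'_v\cong N_v$ on $K^\perp$. The morphism $\beta$ acts bijectively on $b$. By Lemma \ref{LemBranch}, the collection of $\cV$ followed by $X,X'$ satisfies (F1)--(F3). This settles the case $\cU=0$.

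In case (a), mutate the members of $\cU$ through $X$ to obtain the collection $(\cV,X,R_X\cU,X')$. For a member $Y$ of $\cU$ there is a triangle
\[X\xrightarrow{\ \delta\ }R_XY\to Y\to X[1],\]
with $Y$ suitably shifted. As $b(Y)=0$, the morphism $\delta$ acts bijectively on $b$. It spans $\Hom(X,R_XY)$ and induces isomorphisms $\Hom(Z,X)\cong\Hom(Z,R_XY)$ for $Z\in\cV$. It also identifies $\Hom(R_XY,X')$ with the kernel $\Bbbk\beta$ of $\Hom(X,X')\to\Hom(Y,X')$. Finally, a morphism $Y\to Y'$ between members of $\cU$ which acts non-trivially on $N_u$ extends to a morphism of these triangles which is invertible on $X$. So its mutation acts non-trivially on $b$. Together with Lemma \ref{LemBranch} for $\cU$, these facts give (F1)--(F3).
\end{proof}

\subsection{Changing the Kronecker pair}
Apply Proposition \ref{PrpFan} to the branches. In case (a) this gives a surface for $\cV$ with $N_v=b_v$ and a surface for $\cU$ with $N_u=b_u$. In case (b) it gives a single surface with $N_v=b_v$ and $N_u=b_u$. The faithfulness required for the latter is Lemma \ref{LemParallel}(3) for the triples $(Y,Z,X)$.

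\begin{lem}\label{LemBoundary}
If $t_u\neq0$ and $t_v\neq0$, then one of these surfaces has a boundary component which contains neither $u$ nor $v$.
\end{lem}

\begin{proof}
Suppose not. Write $\cV=\Fuk(\Sigma)\star P^o$, and note that $t_v$ is not a scalar. If $\Fuk(\Sigma)=0$, then $o\geq2$, because for $o=1$ the algebra $\End(b_v)=\Bbbk\times\Bbbk$ acts faithfully on the values of $b_v$. Then $|t_v|=o-1>0$ by \eqref{EqEnd}. If $\Fuk(\Sigma)\neq0$, then \eqref{EqEnd} and Lemma \ref{LemSurface}(2) show that $v$ is alone on its boundary component and that $|t_v|=|\varepsilon_v|+o$.

In case (a), the point $v$ is therefore the only marked point of $\Sigma$, and $|t_v|>0$ by Lemma \ref{LemSurface}(2). In the same way $|t_u|>0$. In case (b), the point $u$ is also alone on its boundary component, and $|t_u|=|\varepsilon_u|$. Then $|t_u|+|t_v|=|\varepsilon_u|+|\varepsilon_v|+o>0$. Both cases contradict \eqref{EqDegrees}.
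\end{proof}

\begin{proof}[Proof of Proposition \ref{PrpTwoPoints}]
By Lemma \ref{LemUnobstructed} and Proposition \ref{PrpFan}, it suffices to find a Kronecker pair with at most two active points for which one of the two endomorphisms $t$ vanishes. Suppose that $K$ is not such a pair. By Lemma \ref{LemBoundary} and symmetry, we may assume that $\cV=\Fuk(\Sigma)\star P^o$ and that $\Sigma$ has a boundary component $\partial$ containing neither $u$ nor $v$.

Choose a dissection as in Lemma \ref{LemSurface}(3). Let $\mathcal C$ be generated by $C_1,\dots,C_s$, put $K'=(Y,Y')$, and let $\cG_1$ be generated by the remaining arcs. Then
\[\cT=\langle\mathcal C,K',\cR\rangle,\qquad\cR=\langle\cU,\ \cG_1\star P^o,\ X,\ X'\rangle.\]

We first check that $K'$ is extendable. By Lemma \ref{LemPetal}, we have $\cG_1\star P^o=\langle P_1,\dots,P_o,\cG_1'\rangle$, where $\cG_1'\simeq\cG_1$ as marked categories. The object $X$ restricts to $b_v\oplus b_u$ on $\cG_1'$, where $b_u=0$ in case (a). So $\langle\cG_1',X\rangle$ is the Fukaya category of a surface with at least two marked points. By Lemma \ref{LemSurface}(4), it has a full exceptional collection. Hence so does $\cR$.

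The space $\Hom(Y,Y')$ is spanned by an angle at $v$ and an angle at $z$. Let $\ell_v$ and $\ell_z$ be the corresponding points of $K'$. Each $C_i$ projects to $O_{\ell_v}$. Each of the listed generators of $\cR$ restricts on $K'$ to zero or to $b_v|_{K'}=O_{\ell_z}$. So the left mutation $\cR'$ of $\cR$ through $K'$ projects into the subcategory generated by $O_{\ell_z}$. Since $K'^\perp=\langle\mathcal C,\cR'\rangle$, the pair $K'$ has at most two active points.

The module $N_{\ell_v}$ of $K'$ vanishes on $\cR'$. It is represented by $C_s$, or is zero if $s=0$. Its endomorphisms are thus scalars, and $t_{\ell_v}=0$.
\end{proof}

\section{The classification and tame self-injective algebras}

\noindent We now combine the three cases and deduce the theorems of the introduction.

\subsection{Proof of the classification}

\begin{thm}\label{ThmMain}
Let $\cT$ be a connected category with a full exceptional collection. The following are equivalent:
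\begin{enumerate}
\item $\cT$ is tame;
\item $\cT$ is mild;
\item $\cT\simeq\per\Lambda$ for an algebra $\Lambda$ from the list in Theorem \ref{IntroA}.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition \ref{PrpListTame} shows that (3) implies (1), and Proposition \ref{PrpTameMild} shows that (1) implies (2). We deduce (3) from (2) by induction on the length of the collection. By Propositions \ref{PrpDynkin}, \ref{PrpSquid} and \ref{PrpTwoPoints}, the category $\cT$ belongs to a Dynkin quiver, a squid algebra or a graded skew-gentle algebra.

In the second case, deleting the vertex $X'$ leaves a star-shaped quiver without relations. Its derived category is mild, hence tame by induction. So the star is Dynkin or Euclidean. This means that the weights of the squid are domestic or tubular. In the domestic case the squid is derived equivalent to a quiver of type $\tilde D$ or $\tilde E$ \cite{GL}.

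Finally, suitably oriented quivers of types $A$, $D$ and $\tilde D$ have skew-gentle path algebras. They are given by one main thread in which none, one or both of the two end elements are fixed by $\iota$, all other threads being singletons.
\end{proof}

\noindent Theorems \ref{IntroA} and \ref{IntroB} are the case $\cT=\per A$.

\subsection{Graded stable categories}

\begin{thm}\label{ThmSelfinjective}
Let $B=\bigoplus_{i\geq0}B_i$ be a finite dimensional tame graded self-injective algebra with $B_0$ semisimple. Then $\stgr B$ is a finite product of categories as in Theorem \ref{ThmMain}.
\end{thm}

\begin{proof}
For a primitive idempotent $e\in B_0$ and $i\geq0$, consider the quotient $eB(i)_{\leq0}$ of the projective module $eB(i)$ generated in degree $-i$. Let $T$ be the sum of the non-projective modules of this form, one from each isomorphism class. By \cite{Ya}, the module $T$ is a tilting object of $\stgr B$. The projective cover of a summand of $T$ has its socle in positive degree, so it receives no non-zero map from $T$. Hence the algebra $\Gamma$ of degree-preserving endomorphisms of $T$ is also its stable endomorphism algebra. A non-invertible map between summands lands in the radical, so it vanishes unless $i$ increases. Thus the quiver of $\Gamma$ is acyclic, and $-\otimes_\Gamma T$ induces an equivalence $\per\Gamma\simeq\stgr B$.

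Suppose that $\per\Gamma$ is wild, with a family over $\operatorname{Spec}R$. Tensor the family with $T$, resolve it over $B\otimes R$, and take a high syzygy. After shrinking $\operatorname{Spec}R$, we obtain a graded $B\otimes R$-module which is free over $R$. Each fibre is the sum of a projective module and one non-projective indecomposable module, and each of the latter occurs finitely often. This remains true when the grading is forgotten \cite{GG}, because only finitely many degrees occur. Since $B$ is tame, all such modules lie in finitely many one-parameter families, which is impossible. So $\per\Gamma$ is tame, and Theorem \ref{ThmMain} applies to the blocks of $\Gamma$.
\end{proof}

\subsection{Concluding remarks}

\begin{rem}
Theorem \ref{ThmSelfinjective} applies to every Brauer graph algebra. In the presentation of \cite[Section 1]{OZ}, give each arrow around a vertex of valency $r$ and multiplicity $m$ the degree $L/(rm)$, where $L$ is a common multiple of the numbers $rm$. All defining relations are then homogeneous.
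\end{rem}

\begin{rem}
The skew-gentle algebra in Theorem \ref{IntroA} is allowed to carry a non-trivial grading, and its quiver may have oriented cycles. By the proof of Proposition \ref{PrpListTame}, its perfect complexes embed fully faithfully into those of an ungraded skew-gentle algebra.
\end{rem}

\begin{rem}
Two problems are not settled here. The first is to classify the derived tame algebras without a full exceptional collection, which include the gentle algebras of infinite global dimension. The second is to extend Theorem \ref{IntroC} to self-injective algebras without a positive grading. In both situations the mutations used in Section \ref{SecKronecker} are not available.
\end{rem}

\end{document}
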